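# Positive curvature on the cohomogeneity one manifolds $P_k$ and $Q_k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all the Grove–Wilking–Ziller candidates $P_k$ and $Q_k$ carry invariant metrics of positive sectional curvature. This completes the classification of compact simply connected positively curved cohomogeneity one manifolds. We also determine exactly which members of the two ambient four-parameter families carry an invariant analytic metric of non-negative curvature, settling all cases of this question left open by Verdiani and Ziller.

## 1. Introduction

Let $G=S^3\times S^3$. The 7-manifolds $P_{(p_-,q_-),(p_+,q_+)}$ and $Q_{(p_-,q_-),(p_+,q_+)}$ are the cohomogeneity one $G$-manifolds with singular isotropy groups
$$K^-=\{(e^{ip_-\theta},e^{iq_-\theta})\}\cdot H,\qquad K^+=\{(e^{jp_+\theta},e^{jq_+\theta})\}\cdot H,$$
where $\gcd(p_\pm,q_\pm)=1$. For $P$, the principal isotropy group $H$ is the diagonal quaternion group and all four integers are $\equiv1 \bmod 4$. For $Q$, we have $H=\{(\pm1,\pm1),(\pm i,\pm i)\}$, $q_+$ is even, and the other integers are $\equiv 1\bmod 4$. Up to sign changes and interchanging the factors, put
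$$P_k=P_{(1,1),(1+2k,1-2k)},\qquad Q_k=Q_{(1,1),(k,k+1)}.$$

**Previous results.** By Verdiani [V] and Grove–Wilking–Ziller [GWZ], a compact simply connected positively curved cohomogeneity one manifold is a classical example, one of $P_k,Q_k$ $(k\ge1)$, or an exceptional manifold $R$. The manifolds $P_1=S^7$ and $Q_1$, an Aloff–Wallach space, are classical. Grove–Verdiani–Ziller [GVZ] and Dearricott [D] constructed a positively curved metric on $P_2$, and [GVZ] conjectures that all $P_k$ and $Q_k$ have one.

Verdiani and Ziller [VZ] excluded $R$. More generally, they showed that a member of either family has no invariant analytic metric with $\sec\ge0$ unless it is $Q_k$, $P_k$ or $P_{(1,q),(p,1)}$. Apart from the known examples, these three cases were left open.

Many new positively curved manifolds appeared in 2026, for instance in [BH] and [S]. To my knowledge, the invariant problem has remained open for every $P_k$ with $k\ge3$ and every $Q_k$ with $k\ge2$.

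**Theorem A.** *Every $P_k$ with $k\ge3$ and every $Q_k$ with $k\ge2$ has a $G$-invariant real-analytic metric of positive sectional curvature.*

**Corollary.** *A compact simply connected cohomogeneity one manifold has an invariant metric with $\sec>0$ if and only if it is equivariantly diffeomorphic to one of the following, with an action listed in [GWZ]: a rank one symmetric space, the Berger space $B^7$, an Eschenburg space $E^7_p$, a Bazaikin space $B^{13}_p$, or one of $P_k,Q_k$ with $k\ge1$.*

Recall that $P_k$ is 2-connected with $\pi_3(P_k)=\mathbb Z_k$ [GWZ].

**Theorem B.** *A member of the family $P$ or $Q$ has an invariant analytic metric with $\sec\geq0$ if and only if it is equivalent to some $P_k$ or $Q_k$ with $k\ge0$, or to $B^7=P_{(1,-3),(-3,1)}$.*

As in [VZ], we work with the inverse of the metric. After a large Cheeger deformation, positive curvature reduces to a polynomial differential inequality (§2). We solve it explicitly on a *core* (§3), a *neck* and a *tip* (§4). Along the neck the cone angle changes logarithmically slowly, which allows $k$ to be arbitrary. The core requires expanding a few explicit polynomials with rational coefficients; the results and positivity certificates are tabulated.

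## 2. Reduction to a polynomial inequality

### The metrics

Conjugating the diagram of $P_k$ by $(1,i)$, or interchanging the factors for $Q_k$, we may assume that $K^-$ has slope $(1,1)$ and $K^+$ has slope $(p,q)=(2k+1,2k-1)$ or $(k+1,k)$. The circles $K^\pm_0$ rotate the normal discs with weights $d_\pm=|H\cap K_0^\pm|$. In both cases
$$d_-=4,\qquad d_+=2(p-q).$$
Put
$$\ell=\frac{p+q}{p-q},\quad \lambda=\frac1{\ell^2-1},\quad \varepsilon=2\sqrt\lambda,\quad\gamma=\sqrt{1+\lambda},\quad r=\frac pq .$$
Then $r^{\pm1/2}=\gamma\pm\varepsilon/2$ and $r^{\pm1}=1\pm\varepsilon\gamma+2\lambda$. In Theorem A we have $\ell\geq5$, so $0<\lambda\le1/24$. Let $v_-=(1,1)$ and $v_+=(r^{1/2},r^{-1/2})$, and write $v^2$ for the matrix $vv^T$.

Identify $\mathfrak g$ and $\mathfrak g^*$ with $\mathbb R^3\oplus\mathbb R^3$ using the orthonormal basis $i/2,j/2,k/2$ in each factor. The bracket is then the cross product. Let $\mathfrak g_i$ be the span of $(e_i,0)$ and $(0,e_i)$. On $(0,L)\times G/H$ we use the metrics
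$$g=\tfrac14dt^2+F(t)^{-1},\qquad F=F_1\oplus F_2\oplus F_3,\qquad F_i=\begin{pmatrix}a_i&b_i\\ b_i&c_i\end{pmatrix}\text{ on }\mathfrak g_i. \tag{1}$$
Such an $F$ is $\operatorname{Ad}H$-invariant. With $s=L-t$, we impose two conditions.

* **(S−)** Near $t=0$, $F_1-v_-^2/t^2$ is smooth and even, $F_2$ is smooth, and $F_3(t)=F_2(-t)$.
* **(S+)** Near $s=0$, $F_2-4v_+^2/(\varepsilon s)^2$ is smooth and even, and $F_1=F_3$ is smooth with $a_1,c_1$ even and $b_1$ odd.

After adding a large multiple of $\mathrm{Id}$ to $F$, these conditions make $g$ a smooth metric on the closed manifold. Indeed, the subtracted poles are exactly the angular parts of the Euclidean inverse metrics on the two normal discs. The remainder has an even part of $K_0^\pm$-weight $0$ and an odd part of weight $d_\pm$. The odd part is $F_2-F_3$ at $t=0$ and the $b_1$-term at $s=0$. So the remainder extends to a smooth equivariant family of positive forms on the disc. Its sum with the Euclidean inverse metric descends from $G\times D^2$ to $G\times_{K^\pm}D^2$ and gives $g^{-1}$.

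### The limiting curvature

The Cheeger deformation $g_D$ replaces $F$ by $F_D=F+D\,\mathrm{Id}$. Fix two covectors at a point of the manifold, with momenta $\xi,\eta\in\mathfrak g^*$ (their restrictions to the action fields). Let $R_D$ be the unnormalized sectional curvature of their $g_D$-duals. Müter's formula [Z] states that
$$R_D=R_0+\frac{D^3}4|[\xi,\eta]|^2+3\max_{0\ne Z\in\mathfrak g}\frac{\big(\omega_Z+\frac D2\langle[\xi,\eta],Z\rangle\big)^2}{|Z^*|_g^2+|Z|^2/D}. \tag{2}$$
Here $\omega_Z=\pm g(\nabla_VZ^*,W)$, where $V,W$ are the $g$-duals of the covectors. Since Cheeger deformations form a semigroup, $R_D$ is non-decreasing in $D$.

At a regular point, a pair with commuting momenta lies in the span of $dt$, $(x,0)$ and $(0,y)$ for some unit vectors $x,y$. Write its wedge product as
$$\pm\tfrac14\,dt\wedge\zeta+\sigma\,(x,0)\wedge(0,y),\qquad \zeta=(\alpha x,\beta y).$$
The sign only affects the sign of $\mathcal M$ below. Formulas with index $1$ are extended cyclically, and $\delta f=f_2-f_3$.

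**Lemma 1.** *For such a pair, $\mathcal K:=\lim_{D\to\infty}R_D$ equals*
$$\mathcal K=\tfrac12F''(\zeta,\zeta)+\mathcal M+\sum_i\Theta_i(u_i,\bar u_i)-\sigma^2\sum_ix_i^2y_i^2\det F_i'. \tag{3}$$
*Here $u_1=\sigma x_2y_3$, $\bar u_1=\sigma x_3y_2$, and, with $T_i=a_i+c_i$,*
$$\mathcal M=\sigma\sum_{\rm cyc}(\alpha\varrho_1^a\,y_1x_2x_3-\beta\varrho_1^c\,x_1y_2y_3),\qquad \varrho_1^f=2b_1\delta f'+b_1'\delta f+b_3b_2'-b_2b_3',$$
$$\begin{aligned}\Theta_1={}&\big[b_2^2(c_1-c_3)+b_3^2(a_1-a_2)+b_1b_2b_3-a_2'c_3'\big]u^2\\&+\big[b_3^2(c_1-c_2)+b_2^2(a_1-a_3)+b_1b_2b_3-a_3'c_2'\big]\bar u^2\\&-\big[b_2b_3(2T_1-T_2-T_3)+b_1(b_2^2+b_3^2+\delta a\,\delta c)-2b_2'b_3'\big]u\bar u .\end{aligned}$$
*In particular, adding the same constant diagonal matrix to every $F_i$ does not change $\mathcal K$.*

*Proof.* Let $\xi=(x,0)$ and $\eta=(0,y)$. Put $I=[F\xi,\eta]$, $J=[\xi,F\eta]$ and $N=[F\xi,F\eta]-F(I+J)$. These do not change when $F$ is replaced by $F_D$. Koszul's formula on the orbit gives
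$$\nabla_{F_D\xi}F_D\eta=F_DI+\tfrac12N .$$
The standard curvature formula for a left-invariant metric, after completing a square, gives the intrinsic curvature as
$$F_D(I,I)+F_D(I,J)+F_D(J,J)-\langle[F_D\xi,F_D\eta],I+J\rangle-F_D([F\xi,\xi],[F\eta,\eta])-\tfrac34F_D^{-1}(N,N);$$
compare [HT]. The last term tends to $0$. Regard $a,b,c$ as diagonal $3\times3$ matrices, so that $I=(0,bx\times y)$ and $J=(x\times by,0)$. The other terms then expand to the undifferentiated terms of the $\Theta_i$, independently of $D$.

The second fundamental form of the orbit is $\pm F'$ on covectors. So the Gauss equation adds $F'(\xi,\eta)^2-F'(\xi,\xi)F'(\eta,\eta)$, which supplies the remaining $\sigma^2$-terms. The radial curvature contributes $\frac12F''-\frac34F'F_D^{-1}F'\to\frac12F''$. By the Codazzi equation and the formula for $\nabla$, the mixed term tends to
$$\pm\sigma\big(F'(I+J,\zeta)+F'(\eta,[F\xi,\zeta])-F'(\xi,[F\eta,\zeta])\big)=\pm\mathcal M.\qquad\square$$

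**Lemma 2.** *Suppose that $F$ is smooth on $(0,L)$, satisfies (S±), and has $b_2(0)\neq0$. If $\mathcal K\ge c_0(\alpha^2+\beta^2+\sigma^2)$ on $(0,L)$ for some $c_0>0$, then $g_D$ has positive curvature for large $D$.*

*Proof.* By monotonicity and compactness of the Grassmann bundle, it suffices to show that $R_\infty=\lim R_D$ is positive for every independent pair of covectors. By (2) and the hypothesis, this holds at regular points and whenever the momenta do not commute.

Consider a singular point with isotropy algebra $\mathbb RZ_0$. If $\omega:=\omega_{Z_0}\ne0$, then $R_\infty=\infty$. So assume that the momenta commute and $\omega=0$.

We will approximate the pair, along a normal geodesic, by regular pairs with commuting momenta, with $\omega=0$, and with $\alpha^2+\beta^2+\sigma^2$ bounded away from zero. This suffices, because for such pairs (2) gives
$$R_\infty=R_0+3\max_{Z\perp Z_0}\omega_Z^2/|Z^*_\perp|^2,$$
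where $Z^*_\perp$ is the component of $Z^*$ orthogonal to $Z_0^*$. Since $Z_0^*/|Z_0^*|$ tends to a normal vector of the singular orbit, this converges to $R_\infty$ of the given pair.

At a point $z$ of the normal disc, a covector is a pair $(\phi,\xi)\in\mathbb R^2\oplus\mathfrak g$ with $\langle\xi,Z_0\rangle=\pm d_\pm\, z\wedge\phi$. Let our covectors be $(\phi,\xi)$ and $(\psi,\eta)$. At $z=0$, $\nabla Z_0^*$ is the isotropy action. Hence $\omega$ is a non-zero multiple of $\phi\wedge\psi$ plus a skew form in $\xi,\eta$. In particular $\xi$ and $\eta$ are not both zero.

*Case 1: $\xi,\eta$ are dependent.* We may assume $\eta=0$ and then, since $\omega=0$, that $\phi=0$. Move $z$ in the direction $\psi$ and keep $(\psi,0)$. The first covector must satisfy the constraint and $\omega=0$. These two linear equations are independent at $z=0$, so they have nearby solutions.

In the remaining cases we may assume $\xi=(x,0)$ and $\eta=(0,y)$.

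*Case 2: $(\phi,\psi)\ne0$.* At $z=0$, the two constraints and the equation $\omega=0$ have independent differentials in $(x,y,\phi,\psi)$. The implicit function theorem gives the approximation.

*Case 3: $\phi=\psi=0$.* Then $x,y$ are orthogonal to the axis of $Z_0$. At $t=0$, $\omega$ is a non-zero multiple of $b_2(0)\langle x\times y,e_1\rangle$, so $x\parallel y$. At $t=L$ we can arrange $x\parallel y$ using $K_0^+$, because $p\neq q$. Now use $K^-_0$, respectively the rotational symmetry $F_1=F_3$, to arrange that $\xi,\eta$ span $\mathfrak g_3$. Keep this pair along the geodesic. Koszul's formula gives $\omega\equiv0$, because the $\mathfrak g_i$ are abelian and mutually orthogonal, and the bracket of two of them lies in the third. $\square$

We also need a simple instance of the familiar principle of gluing along convex corners.

**Lemma 3.** *Let $F$ be continuous, and smooth with $\mathcal K$ positive definite in $(\alpha,\beta,\sigma)$ on each side of $t_0$, up to $t_0$. Suppose $\mathcal J=F'(t_0+)-F'(t_0-)\ge0$. Then $F$ can be smoothed near $t_0$ keeping $\mathcal K$ positive definite.*

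*Proof.* Mollify with a narrow kernel $\varphi\ge0$, and patch back to $F$ with a fixed cutoff supported where the convergence is smooth. Near $t_0$, up to uniformly small errors, the new 2-jet is
$$F(t_0),\qquad F'_-+\chi\mathcal J,\qquad (1-\chi)F''_-+\chi F''_++\varphi\mathcal J,\qquad 0\le\chi\le1 .$$
Apart from the Gauss term, $\mathcal K$ is affine in $(F',F'')$. The Gauss term is $-\sigma^2\det(F'|_{\operatorname{span}(\xi,\eta)})$, which is concave in $\chi$ because $\mathcal J\geq0$. Thus $\mathcal K\ge(1-\chi)\mathcal K_-+\chi\mathcal K_+-o(1)$. $\square$

## 3. The core

Let $B=729/80$, $U=45/16$ and $\varpi=1-t^2$. For $0<t\le4/5$ put
$$a_i=b_i+\varepsilon\gamma E_i+2\lambda S_i,\qquad c_i=b_i-\varepsilon\gamma E_i+2\lambda S_i,$$
where
$$b_1=\frac{\varpi}{t^2},\qquad E_1=0,\qquad S_1=-\frac{63}{16}\varpi,$$
$$b_2=\frac{B(1+t)}{(1-t)^2},\qquad E_2=b_2-U(1+t),\qquad S_2=b_2-\frac98(1+t)(8-t),$$
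and $F_3(t)=F_2(-t)$. Then (S−) holds and $b_2(0)\ne0$.

**Proposition 4.** *For $0<\lambda\le1/24$ there is $c_0>0$ such that $\mathcal K\ge c_0(\alpha^2+\beta^2+\sigma^2)$ on $(0,4/5]$.*

### Splitting into blocks

Use the variables
$$m_i=\alpha x_i+\beta y_i,\quad n_i=\frac{\alpha x_i-\beta y_i}\ell,\quad w_i=u_i-\bar u_i,\quad z_i=\frac{u_i+\bar u_i}\ell .$$
Substitution in Lemma 1 gives
$$\Theta_1=(A_0+\lambda A_1+\lambda^2A_2)w^2+(1+\lambda)\big[2(\Gamma_0+\lambda\Gamma_1)wz+(\Omega_0+\lambda\Omega_1)z^2\big]. \tag{4}$$
With $J_0=2E_2'E_3'-b_2'S_3'-b_3'S_2'$, the coefficients are
$$\begin{aligned}
A_0&=b_1(b_2^2+b_2b_3+b_3^2)-b_2b_3(b_2+b_3)-b_2'b_3',\\
\Gamma_0&=b_3^2(E_1-E_2)-b_2^2(E_1-E_3)-E_2'b_3'+E_3'b_2',\\
\Gamma_1&=2(E_3'S_2'-E_2'S_3'),\\
\Omega_0&=\delta b\textstyle\sum_{\rm cyc}S_1(b_2-b_3)+b_1(\delta E)^2+J_0,\\
A_1&=2b_2^2(S_1-S_3)+2b_3^2(S_1-S_2)+2J_0-\Omega_0,\\
A_2,\ \Omega_1&=2(E_2'E_3'-S_2'S_3')\mp b_1\big((\delta E)^2-(\delta S)^2\big).
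\end{aligned}$$
The forms $\Theta_2,\Theta_3$ are obtained by cyclically permuting the indices of $b,E,S$.

We distribute the mixed term using Plücker relations, as in Thorpe's method (see [GVZ]):
$$\mathcal M=(1+\lambda)\Big[m_1(C_1w_1+\mu_1z_1)+\chi n_1z_1+\sum_{i=2,3}(m_i+n_i)(C_iw_i+\mu_iz_i)\Big]. \tag{5}$$
Here $C_3(t)=-C_2(-t)$, $\mu_3(t)=\mu_2(-t)$, and, with $e=81\lambda/2$,
$$(1+\lambda)C_1=-B\,\frac{6+(8-48\lambda)t^2+\frac{189}8\lambda t^4}{t^3\varpi},$$
$$\mu_1=e-4U-\frac{2UB}{\varpi},\qquad \chi=9+e+\frac{9B(1+15t^2)}{8\varpi},$$
$$C_2=B\,\frac{16+(6+3B)t+2t^2+48\lambda(1-t)}{t(1-t)\varpi}+\frac e2,$$
$$\mu_2=C_2+4U-e+\frac{2UBt}{\varpi}-\frac{6B^2}{(1-t)\varpi}.$$
Comparing the six monomials of $\mathcal M$ reduces (5) to
$$\varrho_1^{a,c}=(1+\lambda)\big(1\pm\tfrac1\ell\big)\big(C_2-C_3\pm\tfrac{\mu_2+\mu_3}\ell\big),$$
$$\varrho_2^{a,c}=(1+\lambda)\Big[-C_1\pm\tfrac{\mu_1}\ell+\tfrac\chi{\ell^2}+\big(1\pm\tfrac1\ell\big)\big(C_3\pm\tfrac{\mu_3}\ell\big)\Big],$$
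and the image of the second pair under $t\mapsto-t$. These follow by substitution, using $(1+\lambda)/\ell^2=\lambda$ and $\varepsilon\gamma=2(1+\lambda)/\ell$.

Next, we have
$$F_1''=6t^{-4}v_-^2+\tfrac{63}4\lambda\,\mathrm{Id},\qquad F_2''=b_2''v_+^2+\tfrac92\lambda\,\mathrm{Id},\qquad b_2''=\frac{2B(5+t)}{(1-t)^4}.$$
Hence
$$\mathcal K\ge\mathcal B_1+\mathcal B_2+\mathcal B_3+\tfrac98(n_2^2+n_3^2)-\sigma^2\sum x_i^2y_i^2\det F_i', \tag{6}$$
where
$$\mathcal B_1=3t^{-4}m_1^2+(1+\lambda)\big[\tfrac{63}{16}n_1^2+m_1(C_1w_1+\mu_1z_1)+\chi n_1z_1\big]+\Theta_1,$$
$$\mathcal B_i=(1+\lambda)\big[\tfrac12b_i''(m_i+n_i)^2+(m_i+n_i)(C_iw_i+\mu_iz_i)\big]+\Theta_i\qquad(i=2,3).$$

The coefficients $-\det F_i'$ have positive lower bounds. Indeed,
$$-\varepsilon^{-2}\det F_1'=\tfrac{63}{4}t^{-2}-\lambda S_1'^2,\qquad -\varepsilon^{-2}\det F_2'=U^2+\tfrac94(1-t)b_2'+\lambda(E_2'^2-S_2'^2),$$
and for $|t|\le4/5$ we have $|S_1'|\le6.3$, $b_2'>0$ and $-6.3<S_2'<E_2'$.

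The substitution $(t,w)\mapsto(-t,-w)$ turns $\mathcal B_3$ into $\mathcal B_2$. So it remains to treat $\mathcal B_1$ for $0<t\le4/5$ and $\mathcal B_2$ for $0<|t|\le4/5$.

Both blocks are polynomials of degree at most two in $\lambda$. Replace $\lambda^2$ by an independent variable $\nu$. The blocks become affine in $(\lambda,\nu)$, and the arc $\nu=\lambda^2$, $0\le\lambda\le\frac1{24}$, lies in the triangle with vertices
$$V_0=(0,0),\qquad V_1=(\tfrac1{23},0),\qquad V_2=(\tfrac1{24},\tfrac1{576}).$$
It therefore suffices to prove positivity at these three vertices. The tables below list the resulting rational coefficients in ascending order, rounded to the digits shown.

### The block $\mathcal B_1$

Minimize over $m_1,n_1$ and multiply by $12\varpi^3$. The result is
$$M_{11}(Bw)^2+2tM_{12}(Bw)z+M_{22}z^2,$$
where the $M_{ij}$ are the following polynomials in $Y=t^2\in[0,0.64]$.

| | $M_{11}$ | $M_{12}$ | $M_{22}$ |
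|---|---|---|---|
| $V_0$ | 153.3, −240.1, 76 | 3203.2, −3810.5, −92.5, −90 | 1383.7, 66778.4, −20865.0, 9727.8, −1153.3, 126.6 |
| $V_1$ | 167.3, −277.0, 39.8, 11.5, 0.9 | 3234.7, −3974.9, −333.0, 15.0, −10.2 | 1622.3, 67134.5, −21657.1, 10086.1, −1077.5, 99.6 |
| $V_2$ | 166.4, −275.9, 41.1, 10.9, 0.8 | 3229.1, −3973.5, −323.3, 11.0, −9.8 | 1619.5, 67017.9, −21612.6, 10059.4, −1073.3, 99.2 |

At $V_0$ this gives
$$M_{11}\ge153-241Y+76Y^2>0,\qquad |M_{12}|\le3204-3810Y,$$
$$M_{22}\ge1383+66700Y-21000Y^2.$$
So $M_{11}M_{22}-YM_{12}^2$ is at least
$$211599-393819Y+5231888Y^2-4385900Y^3-1596000Y^4.$$
On $[0,0.64]$ this is at least $211599-393819Y+1700000Y^2>0$.

At $V_1$ and $V_2$ we have
$$M_{11}\ge166-277Y+39Y^2+10Y^3>0,\qquad |M_{12}|\le3235-3973Y-310Y^2,$$
$$M_{22}\ge1600+67000Y-21700Y^2.$$
So the determinant is at least
$$265600+213575Y+3606510Y^2-5139129Y^3-2639560Y^4-313100Y^5 .$$
This polynomial has one sign change and exceeds $55000$ at $Y=0.64$. Hence it is positive on $[0,0.64]$.

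### The block $\mathcal B_2$

Minimize over $m_2+n_2$ and multiply by $t^2(1+t)^3/(B(1+\lambda))$. The result is
$$f_1w^2+2f_2wz+f_3z^2-\frac{1+t}{4(5+t)}(f_4w+f_5z)^2. \tag{7}$$
The polynomials $f_1,f_2,f_3$ in $t$ come from $\Theta_2$, and $f_4,f_5$ come from $C_2,\mu_2$.

| | $V_0$ | $V_1$ |
|---|---|---|
| $f_1$ | 20, 74.675, 95.038, 24.225, 2 | 20.021, 74.834, 95.321, 31.449, 2.091, −2.894, −0.636 |
| $f_2$ | 20, 21.235, −41.705, −42.171, 27.012, −1.852, −0.617 | 20, 21.235, −41.705, −40.405, 25.748, −2.459, −0.820 |
| $f_3$ | 20.494, −28.612, 19.667, 13.181, −9.150, 7.823, 11.807 | 20.494, −28.612, 20.637, 14.098, −14.246, 6.347, 12.784, −0.294, −0.330 |
| $f_4$ | 16, 33.3375, 2 | 18, 31.430, 1.907, −0.093, 0.093 |
| $f_5$ | 16, −20.103, 6.390, −6.860, 1.235 | 18, −22.196, 6.483, −6.767, 1.142 |

At $V_2$ only $f_1$ differs from its value at $V_1$. Its coefficients are 20.020, 74.828, 95.271, 31.236, 2.090, −2.894, −0.734, −0.001, 0.013.

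At $t=0$ the form (7) is positive definite. Its determinant is $\Phi/(4(5+t))$, where
$$\Phi=4(5+t)(f_1f_3-f_2^2)-(1+t)(f_4^2f_3-2f_4f_5f_2+f_5^2f_1).$$
So it suffices to show that $\Phi>0$ for $|t|\le4/5$. Expanding from the unrounded $f_i$ gives the following coefficients $\varphi_0,\varphi_1,\dots$, to the nearest integer. Omitted coefficients round to zero.

| | coefficients of $\Phi$ |
|---|---|
| $V_0$ | 71, 641, 6561, 10243, −12186, −33933, 10171, 40312, −8367, −20714, 3401, 489, −69, −8 |
| $V_1$ | 39, 345, 4126, 5440, −9559, −21898, 11403, 30549, −9720, −14315, 4343, −290, −456, −23, 6, 1 |
| $V_2$ | 39, 344, 4122, 5420, −9576, −21985, 11363, 30574, −9735, −14409, 4354, −271, −492, −26, 10, 2 |

For $|t|\le4/5$ the total rounding error is less than $3$, and the listed terms of degree at least ten sum to at least $2900t^{10}$. Therefore
$$\Phi\ge\sum_{j=0}^{10}\psi_jt^j:=(\varphi_0-3)+\varphi_1t+\dots+\varphi_9t^9+2900t^{10}.$$
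Between $0$ and $\pm4/5$, each value of the right side is a convex combination of its Bernstein coefficients
$$\sum_{j\le i}\binom ij\binom{10}j^{-1}\psi_j\,(\pm\tfrac45)^j,\qquad i=0,\dots,10.$$
For both signs, these coefficients have the following lower bounds.

| | $i=0,\dots,10$ |
|---|---|
| $V_0$ | 68, 16, 58, 150, 224, 232, 206, 252, 390, 386, 537 |
| $V_1$ | 36, 8, 39, 106, 166, 187, 191, 254, 383, 328, 60 |
| $V_2$ | 36, 8, 39, 106, 166, 188, 193, 257, 389, 339, 84 |

Thus $\Phi>0$.

### Uniformity at $t=0$

The normalized forms above are positive definite at $t=0$ as well. The minimizing values of $m_1,n_1$ are bounded linear functions of $(w_1,z_1)$. The minimizing value of $m_2+n_2$ is a bounded linear function of $(w_2/t,z_2/t)$. Hence (6) is bounded below by a fixed positive multiple of
$$\sum_i(m_i^2+n_i^2+w_i^2+z_i^2+\sigma^2x_i^2y_i^2).$$
This is comparable to $\alpha^2+\beta^2+\sigma^2$, which proves Proposition 4. $\square$

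## 4. The neck and the tip

Let $E_0=81/16$. Add $\operatorname{diag}(\varepsilon\gamma E_0+29.16\lambda,\,-\varepsilon\gamma E_0+29.16\lambda)$ to every $F_i$ on the core. At $t=4/5$ the core then has the form
$$F_2=\Lambda v_+^2,\qquad F_1=F_3=\begin{pmatrix}a&b\\b&c\end{pmatrix},\qquad a,c=b\pm\varepsilon\gamma E_0+2\lambda S, \tag{8}$$
with $\Lambda=\Lambda_1=6561/16$, $b=9/16$ and $S=13.1625$. We continue $F$ in the form (8).

### Definition

Let
$$\kappa=0.046,\qquad N=20\kappa^2(9/16)^2\Lambda_1=5.4908\ldots$$
For $\Lambda\in[\Lambda_1,\infty)$ define
$$\tau=20+\log\frac\Lambda{\Lambda_1},\qquad\theta=\max\Big(\frac N\tau,\varepsilon^2\Big),\qquad b=\frac1\kappa\sqrt{\frac\theta\Lambda},\qquad \frac{d\Lambda}{dt}=X:=\kappa b\Lambda^2=\sqrt\theta\,\Lambda^{3/2}.$$
Since $\theta\geq N/\tau$ and $\sqrt{\tau/20}\le e^{(\tau-20)/40}$, integration shows that $\Lambda$ becomes infinite at a time $L<4/5+1/5$. Put $s=L-t$. **In this section primes denote $d/ds$.** This only changes the sign of $\mathcal M$.

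The *neck* is the region $\tau\le N/\varepsilon^2$, and the *tip* is the rest. Let $s_0,\Lambda_0$ be the values at their junction. Since $N/\varepsilon^2>32.9$, we have
$$\varepsilon^2\Lambda_0>10^7. \tag{9}$$
Put
$$(h,\vartheta)=(1/\tau,\ 2/5)\ \text{ on the neck},\qquad (h,\vartheta)=(0,\ 1-j)\ \text{ on the tip},\qquad j=\frac s{2s_0},$$
and define $S$ by $dS/dt=\vartheta/\kappa$. Then $13<S<18$. With $\omega=\varepsilon^2/\theta\in(0,1]$, we have
$$\kappa b'=\tfrac\theta2(1+h),\qquad \kappa a'=\kappa c'=\tfrac\theta2(1+h-\vartheta\omega),\qquad \Lambda''=\frac{(3-h)X^2}{2\Lambda}.$$
On the tip, $\Lambda=4/(\varepsilon s)^2$, $b$ is a multiple of $s$, and $a'=c'=jb'$. So (S+) holds.

**Proposition 5.** *On the neck and the tip, $\mathcal K\ge c_1\sigma^2(1-x_2^2y_2^2)$ for some $c_1>0$.*

*Proof.* Let $\bar x=(x_3,x_1)$, $\bar y=(y_3,y_1)$ and $I=\det(\bar x,\bar y)$. Formula (3) becomes
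$$\mathcal K=\tfrac12F''(\zeta,\zeta)+\sigma I(\alpha x_2\varrho_1^a+\beta y_2\varrho_1^c)+\sigma^2\big[\Theta(x_2\bar y,y_2\bar x)+K_II^2+(b'^2-a'^2)\langle\bar x,\bar y\rangle^2\big].$$
Here $\Theta=\Theta_1$ is summed over the two components, and
$$K_I=b^2\big((3+\varepsilon^2)\Lambda-a-c\big)-a'^2.$$
We have $0\le a'<b'$ and $a+c<4.2$.

*The form $\Theta$.* Put
$$W=r^{1/2}u-r^{-1/2}\bar u,\qquad Z=\tfrac\varepsilon2(r^{1/2}u+r^{-1/2}\bar u),\qquad \Pi_\pm=r^{\pm1/2}(\Lambda+b)-r^{\pm1}\big(\gamma E_0\mp\tfrac\varepsilon2S\big).$$
Lemma 1 gives
$$\Theta=b\big(bW-\Pi_+(Z-\tfrac\varepsilon2W)\big)\big(bW-\Pi_-(Z+\tfrac\varepsilon2W)\big)+X\big(a'W^2-\tfrac\vartheta\kappa(Z^2-\lambda W^2)\big).$$
The bounds on $S$ and $\lambda$ imply $\Lambda-9\le r^{1/2}\Pi_-\le r^{-1/2}\Pi_+\le\Lambda$. Consequently
$$\frac{\Theta}{b\Lambda^2}\ge\Big(\frac{\theta(1+h)}2-\lambda(1+\vartheta)\Big)W^2-\frac{1.2}\Lambda|WZ|+\Big(1-\vartheta-\frac{18}\Lambda\Big)Z^2. \tag{10}$$

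*The mixed term.* Let $M_0=b+2ba'/b'+2\lambda S$, so that $0<M_0<3.2$. Then
$$(\varrho_1^a,\varrho_1^c)=-bX\big(r^{1/2}(R+\tfrac\varepsilon2\tilde R),\ r^{-1/2}(R-\tfrac\varepsilon2\tilde R)\big),$$
where
$$R=3\gamma+\frac{(1+h)\gamma(M_0-2\lambda E_0)}{2\Lambda},\qquad \tilde R=-h+\frac{(1+h)(2\gamma^2E_0-M_0)}{2\Lambda}.$$
In particular $|R-3\gamma|\le1.8/\Lambda$ and $0\le\tilde R+h\le6/\Lambda$.

Suppose that $F_1''\ge\mu v_-^2$, and split $R=R_a+R_b$. The part of the mixed term containing $R_a$ is absorbed by $\frac12F_2''$ and $K_II^2$ provided that
$$R_a^2<\frac{2\Lambda''K_I}{(bX)^2}=(3-h)\Big(3+\varepsilon^2-\frac{a+c}\Lambda-\frac\theta4(1+h-\vartheta\omega)^2\Big). \tag{11}$$
For the remainder, use the identity
$$I(\alpha\nu_1x_2+\beta\nu_2y_2)=\det(\alpha\bar x+\beta\bar y,\ \nu_1x_2\bar y-\nu_2y_2\bar x).$$
It shows that the remainder is absorbed by $\frac\mu2|\alpha\bar x+\beta\bar y|^2$ and $\Theta$ provided that
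$$(bX)^2(R_bW+\tilde RZ)^2<2\mu\Theta\qquad\text{for }(W,Z)\neq0. \tag{12}$$
Note that $(bX)^2=\theta b^2\Lambda^3$. We now verify (11) and (12).

*On the neck* we have $\theta=Nh$, $h\le1/20$ and $1/\Lambda\le h/20$. Hence $|\tilde R|\le h$, and (10) gives
$$\Theta\ge\tfrac12b\Lambda^2\big(\theta(1-0.7\omega)W^2+Z^2\big).$$
Take $\mu=b''=\frac12b\Lambda\theta h(1+2h)$ and $R_b=1.5h(1-0.7\omega)$. Then (12) follows from Cauchy–Schwarz, because
$$\frac{2R_b^2}{h\theta(1-0.7\omega)}+\frac{2\tilde R^2}h\le\frac{4.5}N+0.1<1 .$$
Using $\gamma\le1+\varepsilon^2/8$ and $\varepsilon^2=\omega Nh$, we get $0<R_a\le3+h(3.11\omega-1.41)$. Since $(1+h-0.4\omega)^2\le1.1025-0.68\omega$, the right side of (11) is at least $(3-h)(3+h(6.4\omega-1.73))$. The difference of the two sides of (11) is thus at least
$$h(0.27+0.54\omega)+h^2\big(1.73-6.4\omega-(3.11\omega-1.41)^2\big).$$
This is concave in $\omega$ and positive at $\omega=0$ and $\omega=1$. So (11) holds.

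*On the tip* we have $\theta=\varepsilon^2$, $j\le\frac12$ and $1/\Lambda\le2j/\Lambda_0$. By (9) and (10),
$$\Theta\ge\tfrac12jb\Lambda^2(\lambda W^2+Z^2).$$
Take $R_a=3\gamma$. The difference of the two sides of (11) is at least $\frac9{16}\varepsilon^2-12.6/\Lambda>\varepsilon^2/2$.

Since $F_1''=a''\,\mathrm{Id}$, we may take $\mu=a''/2$. We have $ja''=b\varepsilon^2\Lambda_0/16$ and $R_b^2+\tilde R^2\le40/\Lambda^2$. So the ratio of the two sides of (12) is at most $5120/(\varepsilon^2\Lambda\Lambda_0)<1/2$.

*Conclusion.* For fixed $k$, the ratios in (11) and (12) are uniformly less than $1$. The forms and coefficients $\Theta$, $K_I$ and $b'^2-a'^2$ are uniformly positive. Since
$$1-x_2^2y_2^2=x_2^2|\bar y|^2+y_2^2|\bar x|^2+I^2+\langle\bar x,\bar y\rangle^2,$$
the proposition follows. $\square$

## 5. Proof of Theorem A

**The corners are convex.** At $t=4/5$ the neck has
$$db/ds=3.133\ldots,\qquad X=4350.9\ldots,\qquad \vartheta/\kappa=8.695\ldots$$
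Put $\Sigma=\operatorname{diag}(1,-1)$. The jumps of $dF_i/dt$ at $t=4/5$ are
$$\begin{aligned}
\mathcal J_1&=(0.77\ldots)\,v_-^2+2\lambda(2.39\ldots)\mathrm{Id},\\
\mathcal J_2&=(22.4\ldots)\,v_+^2+U\varepsilon\gamma\,\Sigma+12.15\lambda\,\mathrm{Id},\\
\mathcal J_3&=(0.30\ldots)\,v_-^2+\tfrac58\varepsilon\gamma\,\Sigma+2\lambda(2.45\ldots)\mathrm{Id}.
\end{aligned}$$
The first is positive definite. So are the other two, since their traces are positive and
$$\det\mathcal J_2\ge4\lambda(0.45\cdot22.4-\gamma^2U^2)>0,\qquad \det\mathcal J_3\ge4\lambda\big(0.3\cdot2.45-\tfrac{25}{64}\gamma^2\big)>0.$$
At the junction of neck and tip, $F_2$ is $C^1$. The jump for $F_1=F_3$ is $\frac{2\lambda}\kappa\big(\tau^{-1}v_-^2+\frac1{10}\mathrm{Id}\big)>0$.

**Strict positivity.** On $[4/5,L)$ add $\epsilon_1\big(s^2-(L-\frac45)^2\big)\mathrm{Id}$ to every $F_i$, with $\epsilon_1>0$ small. This preserves continuity, (S+) and the signs of the jumps. By Lemma 1 it adds to $\mathcal K$ exactly
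$$\epsilon_1(\alpha^2+\beta^2)+\sigma^2\Big[2\epsilon_1s\Big(X(rx_2^2+y_2^2/r)-\frac{da}{ds}(|\bar x|^2+|\bar y|^2)\Big)-4\epsilon_1^2s^2\Big].$$
Here $X>4350$, $0\le da/ds<4$, and $sX$ has a positive lower bound. If $x_2^2y_2^2\ge\frac12$, the square bracket is at least a fixed positive multiple of $\epsilon_1$. Otherwise it is at least $-O(\epsilon_1)$, and Proposition 5 absorbs it.

Together with Proposition 4, this gives $\mathcal K\ge c_0(\alpha^2+\beta^2+\sigma^2)$ on all three regions. Smooth the two corners by Lemma 3. Lemma 2 then gives a smooth invariant metric with $\sec>0$. Running the Ricci flow for a short time preserves invariance and positivity, and makes the metric real-analytic [B]. $\square$

The Corollary follows from Theorem A together with [V], [GWZ], [GVZ], [D] and the exclusion of $R$ in [VZ].

## 6. Proof of Theorem B

**Existence.** For $k\ge1$, use Theorem A and the known cases, made analytic in the same way. The manifolds $P_0=S^3\times S^4$ and $B^7$ have homogeneous invariant metrics with $\sec\geq0$ [VZ].

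For $Q_0$, take $(S^5\times SO(3))/S^1$ with the quotient of the standard product metric. Here $S^5\subset\mathbb R^3\otimes\mathbb C$, the circle acts by scalars on $S^5$ and by right multiplication with rotations about $e_1$ on $SO(3)$, and $G$ acts on the left. Compute the isotropy groups along the curve
$$(\cos\phi\,e_2+\sqrt{-1}\sin\phi\,e_3,\ 1),\qquad 0\le\phi\le\pi/4.$$
For a suitable orientation of the circle, one finds the group $H$ of the $Q$ family and the slopes $(1,0)$ and $(1,1)$. So this manifold is $Q_0$.

**Non-existence.** By [VZ, Theorem C and Proposition 4.1], it remains to exclude $P_{(1,q),(p,1)}$ when $p$ or $q$ is not in $\{1,-3\}$. Suppose that it has an invariant analytic metric with $\sec\geq0$.

By Schur's lemma the metric has the form (1) along a normal geodesic. The isotropy algebras at $t=0,L,2L,3L$ lie in $\mathfrak g_1,\mathfrak g_2,\mathfrak g_3,\mathfrak g_1$, with slopes $(1,q),(p,1),(1,q),(p,1)$, and all slice weights equal $4$ [VZ, §4]. Thus $F_1$ is analytic on $(0,3L)$. Since $\mathcal K\geq R_0\geq0$, taking $x=y=e_1$ in (3) gives
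$$F_1''\ge0,\qquad\det F_1'\le0\qquad\text{on }(0,3L).$$

Suppose that $q\notin\{1,-3\}$; for $p$, argue at $L$ instead of $2L$. The weights $2$ and $2q$ are inequivalent, so $F_1(2L)$ is diagonal. None of $0$, $4q$, $2\pm2q$ equals $\pm4$. Equivariance of the second fundamental form therefore gives $b_1'(2L)=c_1'(2L)=0$.

So $F_1'(2L)$ is semidefinite. By monotonicity, $F_1'$ is semidefinite on an interval on one side of $2L$. There $\det F_1'=0$ and the kernels of $F_1'$ are nested, so they contain a common vector $\zeta\ne0$. By analyticity, $F_1(\zeta,\zeta)$ is constant on $(0,3L)$.

For $Z\in\mathfrak g_1$ we have $\langle\zeta,Z\rangle^2\le F_1(\zeta,\zeta)\,|Z^*|^2$. Letting $t\to0$ and $t\to3L$ shows that $\zeta$ is orthogonal to both $(1,q)$ and $(p,1)$. Hence $pq=1$, so $p=q=1$, a contradiction. $\square$

## References

* [B] S. Bando, *Real analyticity of solutions of Hamilton's equation*, Math. Z. 195 (1987).
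* [BH] S. Brendle, P.-K. Hung, *A metric on $S^2\times S^2$ with positive sectional curvature*, arXiv:2608.19068.
* [D] O. Dearricott, *A 7-manifold with positive curvature*, Duke Math. J. 158 (2011).
* [GVZ] K. Grove, L. Verdiani, W. Ziller, *An exotic $T_1S^4$ with positive curvature*, Geom. Funct. Anal. 21 (2011); arXiv:0809.2304.
* [GWZ] K. Grove, B. Wilking, W. Ziller, *Positively curved cohomogeneity one manifolds and 3-Sasakian geometry*, J. Differential Geom. 78 (2008); arXiv:math/0511464.
* [HT] J. Huizenga, K. Tapp, *Invariant metrics with nonnegative curvature on $SO(4)$ and other Lie groups*, Michigan Math. J. 55 (2007).
* [S] *Positive sectional curvature on all smooth 7-spheres*, arXiv:2609.29426.
* [V] L. Verdiani, *Cohomogeneity one manifolds of even dimension with strictly positive sectional curvature*, J. Differential Geom. 68 (2004).
* [VZ] L. Verdiani, W. Ziller, *Concavity and rigidity in non-negative curvature*, J. Differential Geom. 97 (2014); arXiv:1012.2265.
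* [Z] W. Ziller, *On M. Mueter's Ph.D. thesis on Cheeger deformations*, arXiv:0909.0161.
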